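\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Pmax}{\mathbb{P}_{\max}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\WRP}{\mathrm{WRP}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\ZFC}{\mathrm{ZFC}}

\newtheorem{theorem}{Theorem}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}

\title{Projective Determinacy from a Saturated Ideal and the Failure of $\square(\omega_2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Projective Determinacy holds if there is a saturated ideal on $\omega_1$ and $\square(\omega_2)$ fails. This removes the need for simultaneous stationary reflection from a theorem of Woodin. The main step is that the failure of $\square(\kappa)$ alone implies mouse reflection at $\kappa$.

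We also deduce that $\square(\omega_2)$ holds in the $\Pmax$ extension of $L(\R)$, so that both the Weak Reflection Principle and the tree property fail at $\omega_2$ in that model.
\end{abstract}

\section{Introduction}

The Weak Reflection Principle $\WRP(\omega_2)$ asserts that for every stationary $T\subseteq[\omega_2]^\omega$ there is an uncountable $\gamma<\omega_2$ such that $T\cap[\gamma]^\omega$ is stationary. Its strengthening $\WRP_{(2)}(\omega_2)$ asserts that any two stationary sets reflect at a common $\gamma$. Both principles are consistent relative to a weakly compact cardinal, and a saturated ideal on $\omega_1$ has the consistency strength of one Woodin cardinal (see \cite{jensen_steel}). Woodin found that the combination is far stronger than either part:

\begin{theorem}[Woodin, \cite{woodin}]\label{woodin_theorem}
Suppose that the nonstationary ideal on $\omega_1$ is saturated and that $\WRP_{(2)}(\omega_2)$ holds. Then Projective Determinacy holds.
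\end{theorem}

Steel and Zoble \cite{steel_zoble} later strengthened the conclusion to $\AD^{L(\R)}$. These proofs rely on \emph{mouse reflection}: an operator such as $A\mapsto M_n^\#(A)$ which is defined on all subsets of $\omega_1$ is defined on all subsets of $\omega_2$. To decide whether a sentence holds in the new mouse, one considers the countable hulls whose mice satisfy it and those whose mice do not, and observes that these two sets cannot reflect at the same ordinal. Reflection of single sets is of no use in this argument, which leaves the following:

\begin{question}\label{first_question}
Does a saturated ideal on $\omega_1$ together with $\WRP(\omega_2)$ imply Projective Determinacy?
\end{question}

The answer is yes (Corollary \ref{pd_corollary}), and stationary reflection can be dispensed with altogether. By Veli\v{c}kovi\'c \cite{velickovic}, $\WRP(\omega_2)$ implies the failure of $\square(\omega_2)$. In Theorem \ref{pd_theorem} we obtain Projective Determinacy from this failure and an arbitrary saturated ideal on $\omega_1$, with no assumption on cardinal arithmetic. We do not carry the induction through all of $L(\R)$.

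The new ingredient is Theorem \ref{reflection_theorem}, which says that mouse reflection holds at every regular $\kappa\geq\omega_2$ where $\square(\kappa)$ fails. The closest earlier results are Todorcevic's theorem that such a $\kappa$ is weakly compact in $L$ \cite{todorcevic_pairs}, and Schimmerling's theorem \cite{schimmerling} that if moreover $\kappa\geq 2^{\aleph_0}$ and $\square_\kappa$ fails, then every subset of $\kappa$ belongs to inner models with any finite number of Woodin cardinals. Section \ref{prelims} sets up the fine structure. In Section \ref{the_tree} we arrange mice over the initial segments of a set $B\subseteq\kappa$ into a tree, adapting the square constructions of Jensen \cite{jensen} and Schimmerling and Zeman \cite{sz,zeman_global}. In Section \ref{the_proof} we show that a cofinal branch of this tree produces a mouse over $B$.

Section \ref{applications} contains the proof of Projective Determinacy and an application to $\Pmax$. Woodin showed that the $\Pmax$ extension of a model of $\AD_\R$ in which $\Theta$ is regular satisfies Martin's Maximum for posets of size continuum, and hence $\WRP_{(2)}(\omega_2)$ and the failure of $\square(\omega_2)$ (see \cite{woodin,pmax_squares}). In the $\Pmax$ extension of $L(\R)$ the principle $\WRP_{(2)}(\omega_2)$ fails, as it would produce $\R^\#$. Here again the argument needs pairs of stationary sets.

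\begin{question}\label{second_question}
Assume $\AD^{L(\R)}$. Can $\WRP(\omega_2)$ hold in the $\Pmax$ extension of $L(\R)$? Can $\square(\omega_2)$ fail there?
\end{question}

Corollary \ref{pmax_corollary} answers both parts negatively. Thus $\Pmax$ adds a $\square(\omega_2)$-sequence to $L(\R)$, although $\omega_2$ is measurable in the ground model.

\section{Mouse Reflection from the Failure of $\square(\kappa)$}

\subsection{Preliminaries}\label{prelims}

Throughout this section $\kappa\geq\omega_2$ is a regular cardinal.

\begin{defn}
A \emph{$\square(\kappa)$-sequence} is a sequence $\langle C_\beta:\beta<\kappa\text{ limit}\rangle$ such that:
\begin{enumerate}
\item Each $C_\beta$ is club in $\beta$.
\item $C_\gamma=C_\beta\cap\gamma$ whenever $\gamma<\beta$ is a limit point of $C_\beta$.
\item There is no \emph{thread}, that is, no club $C\subseteq\kappa$ with $C\cap\beta=C_\beta$ for all limit points $\beta$ of $C$.
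\end{enumerate}
The principle $\square(\kappa)$ asserts that there is such a sequence.
\end{defn}

We use the failure of $\square(\kappa)$ in the following form.

\begin{lem}[Folklore]\label{branch_lemma}
Suppose that $\square(\kappa)$ fails. Let $S\subseteq\kappa$ contain a club, and let $\lhd$ be a transitive relation on $S$, contained in $<$, which linearly orders each set $D_\beta=\{\gamma:\gamma\lhd\beta\}$. Suppose that whenever $\beta\in S$ has uncountable cofinality, some final segment of $D_\beta$ is club in $\beta$. Then there is a $\lhd$-chain which is unbounded in $\kappa$.
\end{lem}

\begin{proof}
By restricting to a club and enumerating it, we may assume that $S=\kappa$. Let $\beta<\kappa$ be a limit ordinal. If some final segment of $D_\beta$ is club in $\beta$, let $C_\beta$ be the longest one. Otherwise $\beta$ has countable cofinality, and we let $C_\beta$ be a cofinal set of order type $\omega$.

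If $\gamma$ is a limit point of $C_\beta$, then $D_\gamma=D_\beta\cap\gamma$. So $C_\beta\cap\gamma$ is a final segment of $D_\gamma$ which is club in $\gamma$. It is the longest one, since a longer one could be joined to $C_\beta$. Hence the sequence is coherent and has a thread $C$. For all limit points $\beta$ of $C$ but the first, $C\cap\beta$ has order type above $\omega$ and so is contained in $D_\beta$. Therefore $C$ is a chain.
\end{proof}

We follow the fine structure of \cite{zeman_book}, relativized to a transitive structure $a$ with a distinguished well-ordering. Thus all extenders of a premouse over $a$ have critical point above the ordinals of $a$, and elements of $a$ are free parameters in the definitions of projecta and standard parameters. Sets of ordinals are treated as such structures in the usual way. For the mice used in Section \ref{applications} the choice of indexing does not matter \cite{fuchs}.

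A \emph{mouse} is a premouse all of whose countable elementary substructures collapse to $(\omega_1,\omega_1+1)$-iterable premice. A \emph{level over $a$} is a sound mouse over $a$ which projects to $a$. By comparison, of any two levels over $a$ one is an initial segment of the other. We write $M_n^\#(a)$ for the least level over $a$ which is not $n$-small, when there is one. In particular $M_0^\#(a)$ is $a^\#$.

Fix $B\subseteq\kappa$. For limit $\beta\leq\kappa$ put
\[
a_\beta=\langle J_\beta[B],\in,B\cap\beta\rangle,
\]
and let $E$ be the club of $\beta<\kappa$ with $a_\beta\preceq a_\kappa$. Each $a_\beta$ with $\beta\in E$ satisfies Replacement.

Suppose that $\beta\in E$ and $\cQ$ is a level over $a_\beta$. The \emph{degree} of $\cQ$ is the largest $k$ with $\rho_k(\cQ)>\beta$. Let $R(\cQ)$ be the $k$-th reduct of $\cQ$ by its standard parameter, expanded by constants for $a_\beta$, for $\beta$, and for the part of the standard parameter below $\rho_k(\cQ)$. This is an amenable structure in which $\cQ$ is uniformly interpreted.

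Let $h$ denote the canonical $\Sigma_1$ Skolem function of $R=R(\cQ)$, and let $h[\xi]$ be the $\Sigma_1$ hull of the ordinals below $\xi$. Soundness gives $R=h[\beta]$. Let $h_\eta$ be the part of $h$ whose values and existential witnesses lie in the $\eta$-th stage of the $S$-hierarchy of $R$. The functions $h_\eta$ increase continuously to $h$, and $h_\eta\in R$ for $\eta\in R$.

\begin{defn}
Let $\gamma<\beta$ be in $E$, and let $\cP$ and $\cQ$ be levels over $a_\gamma$ and $a_\beta$ of the same type and degree. A map $\sigma\colon R(\cP)\to R(\cQ)$ is \emph{faithful} if it is $\Sigma_0$-elementary in the expanded language, is the identity on $\gamma$, and sends cardinals above $\gamma$ to cardinals.
\end{defn}

A faithful map sends $\gamma$ to $\beta$, so its range meets $\beta$ in $\gamma$. It is determined by $\cP$ and $\cQ$, because $R(\cP)$ is the $\Sigma_1$ hull of $\gamma$ and $\Sigma_1$ statements persist upwards.

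The next lemma collects the fine structural facts we need. They are those used in the protomouse-free case of \cite{sz}. As in \cite[Section 3]{pmax_squares}, no other case arises because $\beta$ is not overlapped by an extender.

\begin{lem}\label{condensation}
Let $\beta\in E$, let $\cQ$ be a level over $a_\beta$ in which $\beta$ is regular, and let $R=R(\cQ)$. There is a finite $w\subseteq R$ with the following property. Suppose that $\gamma<\beta$, $w\subseteq Y\subseteq R$, and one of the following holds:
\begin{enumerate}[(a)]
\item $Y=h[\gamma]$ and $Y\cap\beta=\gamma$.
\item For some countable $Z\preceq R$ with $\sup(Z\cap\beta)=\gamma$,
\[
Y=\{f(\xi): f\in Z\text{ is a function},\ \dom f\in\beta,\ \xi\in\gamma\cap\dom f\}.
\]
\item $Y$ is the union of an increasing chain of ranges of faithful maps into $R$, and $Y\cap\beta=\gamma$.
\end{enumerate}
Then $\gamma\in E$, and $Y$ is the range of a faithful map $R(\bar\cQ)\to R$ for some level $\bar\cQ$ over $a_\gamma$.
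\end{lem}

\begin{proof}
Let $k$ be the degree of $\cQ$. Every element of $\cQ$ is generated, by the iterated Skolem function, from the standard parameter and an element of $R$. Choose $w$ to generate in this way the solidity witnesses for the standard parameter.

Let $\sigma\colon\bar R\to R$ invert the collapse of $Y$. We first check that $Y\cap\beta=\gamma$, that $\sigma$ is $\Sigma_0$-elementary and preserves cardinals above $\gamma$, and that $\bar R$ is the $\Sigma_1$ hull of $\gamma$. This is immediate in cases (a) and (c). In case (b), $Z\cup\gamma\subseteq Y$, and $\Sigma_0$-elementarity is \L o\'s's theorem. By the regularity of $\beta$, the values below $\beta$ of each $f$ as in (b) have a bound in $Z\cap\beta$, so $Y\cap\beta=\gamma$. Each element of $Z$ is computed by $h$ from ordinals in $Z\cap\beta$ with a witness in $Z$, so $\bar R$ is the $\Sigma_1$ hull of $\gamma$. Finally, $Z$ is cofinal in $Y$. If $R$ has a largest cardinal, then $Z$ contains it, along with surjections from it onto the larger ordinals of $Z$. Hence the image of a cardinal $\nu>\gamma$ of $\bar R$ is at most some cardinal of $R$ which lies in $Z$, and $\sigma(\nu)$ is a cardinal by acceptability.

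It follows that $\sigma(a_\gamma)=a_\beta$, so $\gamma\in E$. By downward extension of embeddings \cite{zeman_book}, $\bar R$ is the $k$-th reduct of a structure $\bar\cQ$ by a very good parameter, and $\sigma$ extends to a $\Sigma_0^{(k)}$-preserving map $\tilde\sigma\colon\bar\cQ\to\cQ$.

The structure $\bar\cQ$ is a premouse of the same type as $\cQ$. Indeed, this is a $\Pi_2$ property of the structure, or of its first reduct in the case of type C, where $k\geq1$. So it passes to $\Sigma_1$-elementary substructures and to direct limits, which covers (a) and (c). In case (b), $\bar\cQ$ is the interpolant of \cite{sz}: it is a fine ultrapower of the countable premouse determined by $Z$, formed with functions whose domains lie below the collapse of $\beta$. If there is a top extender, its critical point is above that ordinal. The ultrapower map is therefore continuous at the successor of the critical point, and the interpolant is a premouse of the same type.

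Since $\bar R$ is the $\Sigma_1$ hull of $\gamma$, the premouse $\bar\cQ$ projects to $a_\gamma$ and has degree $k$. Since $w\subseteq Y$, the preimage of the standard parameter of $\cQ$ has generalized solidity witnesses in $\bar\cQ$. So it is the standard parameter of $\bar\cQ$, and $\bar\cQ$ is sound. All critical points in iterations of $\bar\cQ$ are above its $(k+1)$-st projectum, so the copying construction along $\tilde\sigma$ shows that $\bar\cQ$ is a mouse.
\end{proof}

\subsection{The Tree}\label{the_tree}

Fix a sentence $\psi$ in the language of premice. Over each $a_\beta$ we shall stop at the first level which either satisfies $\psi$ or has too few elementary hulls.

\begin{defn}
Let $\cQ$ be a level over $a_\beta$, let $R=R(\cQ)$, and let $1\leq m<\omega$. An ordinal $\xi<\beta$ is an \emph{$m$-cut} of $R$ if either $\xi=0$, or
\[
h[\xi]\cap\beta=\xi\quad\text{and}\quad h[\xi]\preceq_{\Sigma_m}R.
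\]
The level $\cQ$ is \emph{terminal} if it satisfies $\psi$, or if for some $m$ the $m$-cuts of $R$ are bounded in $\beta$.
\end{defn}

The set of $m$-cuts is closed in $\beta$ and is definable over $R$. We use the same terminology for direct limits of reducts.

\begin{claim}\label{cuts_go_down}
Suppose that $\sigma\colon\bar R\to R$ is $\Sigma_{m-1}$-elementary, is the identity on $\gamma$, and sends $\gamma$ to $\beta$. Then every $m$-cut of $R$ below $\gamma$ is an $m$-cut of $\bar R$.
\end{claim}

\begin{proof}
Let $\xi>0$ be such a cut, and let $\bar h$ be the Skolem function of $\bar R$. As $\sigma$ maps $\bar h[\xi]$ into $h[\xi]$, we have $\bar h[\xi]\cap\gamma=\xi$. This suffices if $m=1$. If $m>1$, then $\sigma$ maps $\bar h[\xi]$ onto $h[\xi]$. From $h[\xi]\preceq_{\Sigma_m}R$ and $\ran\sigma\preceq_{\Sigma_{m-1}}R$ we get $h[\xi]\preceq_{\Sigma_m}\ran\sigma$.
\end{proof}

Let $S$ be the set of $\beta\in E$ such that there is a terminal level over $a_\beta$. For $\beta\in S$ define:
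\begin{enumerate}[(1)]
\item $\cQ_\beta$ is the least terminal level over $a_\beta$, and $R_\beta=R(\cQ_\beta)$.
\item $m_\beta$ is the least $m$ such that the $m$-cuts of $R_\beta$ are bounded in $\beta$. If there is none, $m_\beta=\omega$.
\item $\alpha_\beta$ is the largest $m_\beta$-cut of $R_\beta$ if $m_\beta<\omega$, and is $0$ otherwise.
\end{enumerate}
Note that $\cQ_\beta\models\psi$ if $m_\beta=\omega$. In that case ``$\Sigma_{m_\beta-1}$-elementary'' will mean fully elementary.

\begin{claim}\label{regular}
If $\beta\in S$, then $\beta$ is regular in $\cQ_\beta$.
\end{claim}

\begin{proof}
Suppose that $f\in\cQ_\beta$ maps some $\mu<\beta$ cofinally into $\beta$. Since $a_\beta$ satisfies Replacement, $f$ is not definable over $a_\beta$. So it is first definable over a proper initial segment $\cP$ of $\cQ_\beta$, and $\cP$ is a level. Then $f$ is definable over $R(\cP)$ from ordinals below some $\xi_0\in(\mu,\beta)$. For large $m$, any $m$-cut of $R(\cP)$ above $\xi_0$ would bound the range of $f$. Hence $\cP$ is terminal, contrary to the minimality of $\cQ_\beta$.
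\end{proof}

For $\gamma<\beta$ in $S$, set $\gamma\lhd\beta$ iff $m_\gamma=m_\beta$, $\alpha_\gamma=\alpha_\beta$, and there is a faithful $\Sigma_{m_\beta-1}$-elementary map
\[
\sigma_{\gamma\beta}\colon R_\gamma\to R_\beta.
\]
This relation is transitive, and the maps commute by their uniqueness.

\begin{lem}\label{tree_lemma}
If $\gamma\lhd\beta$, $\gamma'\lhd\beta$ and $\gamma<\gamma'$, then $\ran\sigma_{\gamma\beta}\subseteq\ran\sigma_{\gamma'\beta}$ and $\gamma\lhd\gamma'$.
\end{lem}

\begin{proof}
Let $h$ be the Skolem function of $R_\beta$. If $m_\beta>1$, the two ranges are $h[\gamma]$ and $h[\gamma']$, and the inclusion is clear.

Suppose that $m_\beta=1$, and let $\eta$ and $\eta'$ be the suprema of the ordinals in the two ranges. By $\Sigma_0$-elementarity the ranges are $h_\eta[\gamma]$ and $h_{\eta'}[\gamma']$, so it suffices to show that $\eta<\eta'$. The map $\sigma_{\gamma'\beta}$ sends the $\Sigma_1$ hull of $\gamma$ in $R_{\gamma'}$ onto $h_{\eta'}[\gamma]$. If $\eta'\leq\eta$, then
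\[
h_{\eta'}[\gamma]\cap\beta\subseteq h_\eta[\gamma]\cap\beta=\gamma,
\]
so $\gamma$ is a $1$-cut of $R_{\gamma'}$. This is impossible, as $\gamma>\alpha_\gamma=\alpha_{\gamma'}$.

In either case $\sigma_{\gamma'\beta}^{-1}\circ\sigma_{\gamma\beta}$ witnesses $\gamma\lhd\gamma'$. It preserves cardinals because being a cardinal is a $\Pi_1$ property.
\end{proof}

The following claim lets us recognize predecessors.

\begin{claim}\label{recognition}
Let $\beta\in S$, $m=m_\beta$, and $\gamma\in E\cap(\alpha_\beta,\beta)$. Suppose that $\bar\cQ$ is a level over $a_\gamma$ and that $\sigma\colon R(\bar\cQ)\to R_\beta$ is faithful and $\Sigma_{m-1}$-elementary. Suppose further that:
\begin{enumerate}[(i)]
\item If $m<\omega$, then $R(\bar\cQ)$ has no $m$-cut above $\alpha_\beta$.
\item If $1<m<\omega$, then the $(m-1)$-cuts of $R(\bar\cQ)$ are unbounded in $\gamma$.
\end{enumerate}
Then $\gamma\in S$, $\cQ_\gamma=\bar\cQ$, and $\gamma\lhd\beta$.
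\end{claim}

\begin{proof}
Let $\cP$ be a level which is a proper initial segment of $\bar\cQ$. It has size $|\gamma|$ in $\bar\cQ$, so it belongs to $R(\bar\cQ)$. Then $\sigma$ embeds $\cP$ elementarily into a level which is a proper initial segment of $\cQ_\beta$. Hence $\cP$ is not terminal.

If $m<\omega$, then by (i) and Claim \ref{cuts_go_down} the largest $m$-cut of $R(\bar\cQ)$ is $\alpha_\beta$. So $\bar\cQ$ is terminal, and (ii) gives $m_\gamma=m$. If $m=\omega$, then $\sigma$ is fully elementary. So $\bar\cQ\models\psi$, and the $l$-cuts of $R(\bar\cQ)$ are unbounded for every $l$. In both cases $\cQ_\gamma=\bar\cQ$, $m_\gamma=m$ and $\alpha_\gamma=\alpha_\beta$.
\end{proof}

\begin{lem}\label{club_lemma}
If $\beta\in S$ has uncountable cofinality, then some final segment of $\{\gamma:\gamma\lhd\beta\}$ is club in $\beta$.
\end{lem}

\begin{proof}
Write $R$, $m$, $\alpha$ for $R_\beta$, $m_\beta$, $\alpha_\beta$. By Claim \ref{regular} we may fix $w$ as in Lemma \ref{condensation}. We first find unboundedly many $\gamma\lhd\beta$ with $w\subseteq\ran\sigma_{\gamma\beta}$.

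Suppose that $m=\omega$. The ordinals which are $l$-cuts for every $l$ form a club in $\beta$. For any such $\gamma>0$ with $w\subseteq h[\gamma]$, apply Lemma \ref{condensation}(a) and Claim \ref{recognition}.

Suppose next that $1<m<\omega$. Given $\zeta\in(\alpha,\beta)$ and an $(m-1)$-cut $\delta>\zeta$, let
\[
K_\delta=\{\xi\in(\alpha,\zeta]: h[\xi]\cap\beta=\xi\text{ and }h[\xi]\preceq_{\Sigma_m}h[\delta]\}.
\]
These are closed subsets of the compact space $[\alpha+1,\zeta]$, and they decrease with $\delta$. The structure $R$ is the union of the $\Sigma_{m-1}$-elementary chain of the $h[\delta]$, so an ordinal in every $K_\delta$ would be an $m$-cut of $R$ above $\alpha$. By compactness, $K_{\delta(\zeta)}$ is empty for some $\delta(\zeta)$. Take any $\gamma\in(\alpha+1,\beta)$ which is closed under $\zeta\mapsto\delta(\zeta)$ and has $w\subseteq h[\gamma]$. There are unboundedly many. Such a $\gamma$ is a limit of $(m-1)$-cuts, and the collapse of $h[\gamma]$ has no $m$-cut above $\alpha$. So again $\gamma\lhd\beta$ by Lemma \ref{condensation}(a) and Claim \ref{recognition}.

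Suppose finally that $m=1$. Given $\zeta\in(\alpha,\beta)$ and an ordinal $\eta\in R$, let
\[
K_\eta=\{\xi\in(\alpha,\zeta]: h_\eta[\xi]\cap\beta\subseteq\xi\}.
\]
These sets are closed and decrease with $\eta$. An ordinal in all of them would be a $1$-cut above $\alpha$, so $K_{\eta(\zeta)}$ is empty for some least $\eta(\zeta)\in R$. Let $Z\preceq R$ be countable, containing $w$, $\alpha$, and any prescribed ordinal below $\beta$. Then $\gamma=\sup(Z\cap\beta)$ is less than $\beta$, and Lemma \ref{condensation}(b) gives a faithful $\sigma\colon R(\bar\cQ)\to R$ whose range includes $Z$. For $\zeta\in Z\cap(\alpha,\beta)$ we have $h_{\eta(\zeta)}\in Z$, and its preimage under $\sigma$ shows that $R(\bar\cQ)$ has no $1$-cut in $(\alpha,\zeta]$. These $\zeta$ are cofinal in $\gamma$, so $\gamma\lhd\beta$ by Claim \ref{recognition}.

Now fix $\gamma_0\lhd\beta$ with $w\subseteq\ran\sigma_{\gamma_0\beta}$, and let $\gamma\in(\gamma_0,\beta)$ be a limit of predecessors of $\beta$. We must show that $\gamma\lhd\beta$. By Lemma \ref{tree_lemma}, the ranges of the maps $\sigma_{\gamma'\beta}$, for $\gamma'\lhd\beta$ below $\gamma$, form an increasing chain. Their union contains $w$ and is $\Sigma_{m-1}$-elementary in $R$. By Lemma \ref{condensation}(c) it is the range of a faithful map $R(\bar\cQ)\to R$, and each $R_{\gamma'}$ embeds $\Sigma_{m-1}$-elementarily into $R(\bar\cQ)$.

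If $m<\omega$, an $m$-cut of $R(\bar\cQ)$ above $\alpha$ would by Claim \ref{cuts_go_down} be an $m$-cut of $R_{\gamma'}$ for all large enough $\gamma'$, contrary to $\alpha_{\gamma'}=\alpha$. If $1<m<\omega$, the ordinals $\gamma'$ are $(m-1)$-cuts of $R(\bar\cQ)$. So Claim \ref{recognition} applies.
\end{proof}

\subsection{The Proof}\label{the_proof}

\begin{theorem}\label{reflection_theorem}
Suppose that $\kappa\geq\omega_2$ is regular and that $\square(\kappa)$ fails. Let $B\subseteq\kappa$, and let $\psi$ be a sentence. If for club many $\beta<\kappa$ some level over $a_\beta$ satisfies $\psi$, then some level over $a_\kappa$ satisfies $\psi$.
\end{theorem}

\begin{corollary}\label{sharp_corollary}
Suppose that $\kappa\geq\omega_2$ is regular, $\square(\kappa)$ fails, and $n<\omega$. If $M_n^\#(A)$ exists for every bounded $A\subseteq\kappa$, then $M_n^\#(B)$ exists for every $B\subseteq\kappa$.
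\end{corollary}

\begin{proof}[Proof of Corollary \ref{sharp_corollary}]
Let $\psi$ say that the premouse is not $n$-small. Each $a_\beta$ with $\beta<\kappa$ is coded by a bounded subset of $\kappa$, so $M_n^\#(a_\beta)$ exists. The theorem gives $M_n^\#(a_\kappa)$, and hence $M_n^\#(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reflection_theorem}]
Define $S$ and $\lhd$ from $B$ and $\psi$ as above. By hypothesis $S$ contains a club. Lemmas \ref{branch_lemma}, \ref{tree_lemma} and \ref{club_lemma} give a $\lhd$-chain $D$ which is unbounded in $\kappa$. Let $m$ and $\alpha$ be the common values of $m_\beta$ and $\alpha_\beta$ on $D$.

The direct limit $R^*$ of $\langle R_\beta:\beta\in D\rangle$ is well-founded, since $\kappa$ has uncountable cofinality, and we take it to be transitive. The limit map from $R_\beta$ is $\Sigma_{m-1}$-elementary, is the identity on $\beta$, and sends $\beta$ to $\kappa$. Moreover $R^*=h^*[\kappa]$, where $h^*$ is its Skolem function.

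We claim that $m=\omega$. As $\kappa$ is regular, there is $\xi\in(\alpha,\kappa)$ with $h^*[\xi]\cap\kappa=\xi$ and $h^*[\xi]\preceq R^*$. If $m$ were finite, Claim \ref{cuts_go_down} would make $\xi$ an $m$-cut of $R_\beta$ for every $\beta\in D$ above $\xi$. This contradicts $\alpha_\beta=\alpha$.

Thus each $\cQ_\beta$ with $\beta\in D$ satisfies $\psi$, and the maps $\sigma_{\gamma\beta}$ extend to a commuting system of fully elementary maps $\cQ_\gamma\to\cQ_\beta$. Its direct limit $\cQ$ is a sound premouse over $a_\kappa$ which projects to $a_\kappa$ and satisfies $\psi$. Every countable elementary substructure of $\cQ$ lies in the image of a single $\cQ_\beta$, so $\cQ$ is a mouse.
\end{proof}

\section{Saturated Ideals vs.\ $\square(\omega_2)$}\label{applications}

By a \emph{saturated ideal} we mean a normal proper ideal $I$ on $\omega_1$ such that $P(\omega_1)/I$ has no antichain of size $\aleph_2$. If $G$ is generic for this algebra, then the generic ultrapower $j\colon V\to M$ is well-founded, $j(\omega_1)=\omega_2^V$, and $M$ is closed under countable sequences in $V[G]$.

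\begin{lem}[Folklore]\label{base_case}
If there is a saturated ideal, then every subset of $\omega_1$ has a sharp.
\end{lem}

\begin{proof}
Set forcing adds no sharps for sets of the ground model. For a real $x$, the restriction of $j$ to $L[x]$ is nontrivial, so $x^\#$ exists. Any $A\subseteq\omega_1$ is a countable set of ordinals in $M$. By elementarity $A^\#$ exists in $M$, and hence in $V$.
\end{proof}

We need two standard pieces of the theory of $M_n^\#$. Call a premouse \emph{$n$-guided} if it is sound, it projects to its base, and its proper initial segments are $(n+1)$-small. If such a premouse is iterable, then its strategy picks for each normal tree $\cT$ the branch whose $Q$-structure is an initial segment of $M_n^\#(\mathcal{M}(\cT))$. This has the following consequences.

\begin{lem}[See \cite{steel_pwim,steel_pfa,steel_zoble}]\label{absoluteness}
Let $n<\omega$.
\begin{enumerate}[(a)]
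\item There is a formula which, whenever $H(\omega_2)$ is closed under $M_n^\#$, defines over $H(\omega_2)$ the class of $n$-guided mice in $H(\omega_2)$.
\item Suppose that $V$ is closed under $M_n^\#$. Then so is every set generic extension, and an $n$-guided premouse is a mouse in $V$ iff it is a mouse in the extension. A countable $n$-guided premouse is a mouse iff it is $\omega_1$-iterable.
\end{enumerate}
\end{lem}

\begin{lem}[Steel \cite{steel_cmip}, Jensen--Steel \cite{jensen_steel}; see also \cite{steel_zoble,cmi}]\label{core_model}
Suppose that $V$ is closed under $M_n^\#$ and that there is a saturated ideal. Then $H(\omega_2)$ is closed under $M_{n+1}^\#$.
\end{lem}

\begin{proof}
For a real $x$ this is the relativized form of Steel's theorem on saturated ideals, with the measurable cardinal removed by \cite{jensen_steel}. If $M_{n+1}^\#(x)$ does not exist, then the core model $K(x)$ exists, and this is incompatible with a saturated ideal.

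We recall the usual step from reals to a set $A\subseteq\omega_1$. The set $A$ is countable in the generic ultrapower $M$, so $M$ has a version $\cN_G$ of $M_{n+1}^\#(A)$. As $M$ is closed under countable sequences, $\cN_G$ is $\omega_1$-iterable in $V[G]$. If $G$ and $G'$ are mutually generic, then $\cN_G$ and $\cN_{G'}$ are mice in $V[G\times G']$ by Lemma \ref{absoluteness}(b), so they are equal. Hence $\cN_G\in V[G]\cap V[G']=V$, and it is a mouse in $V$ by the same lemma.
\end{proof}

To apply Lemma \ref{core_model} we need models of $\ZFC$ closed under $M_n^\#$. Let $\psi_n$ say that some proper initial segment $N$ satisfies $\ZFC$ and has, for each ordinal $\xi\in N$, a proper initial segment which is not $n$-small above $\xi$. Inside a mouse, such an $N$ is closed under $M_n^\#$, by the usual background construction. Let $Z_n(a)$ be the least level over $a$ satisfying $\psi_n$. It exists as soon as some mouse over $a$ satisfies $\psi_n$, and it is $n$-guided.

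\begin{lem}\label{zfc_models}
Suppose that $\square(\omega_2)$ fails and that $H(\omega_2)$ is closed under $M_n^\#$. Then $Z_n(a)$ exists for every base $a\in H(\omega_2)$.
\end{lem}

\begin{proof}
Let $N$ be the minimal $M_n^\#$-closed mouse over $a$ of height $\omega_2$ (see \cite{steel_pfa}). It satisfies $\ZFC$ without Power Set, because its height is regular. Suppose that $N$ has a largest cardinal $\nu$. Since $N$ is $(n+1)$-small, the construction of \cite{sz} gives a $\square_\nu$-sequence over $N$, that is, a coherent sequence of clubs of length $\omega_2$ with order types at most $\nu$. Such a sequence has no thread, a contradiction. So $N\models\ZFC$, and any proper initial segment which is elementary in $N$ witnesses $\psi_n$.
\end{proof}

\begin{theorem}\label{pd_theorem}
Suppose that there is a saturated ideal on $\omega_1$ and that $\square(\omega_2)$ fails. Then $M_n^\#(B)$ exists for every $n<\omega$ and every $B\subseteq\omega_2$. In particular, Projective Determinacy holds.
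\end{theorem}

\begin{corollary}\label{pd_corollary}
Suppose that there is a saturated ideal on $\omega_1$. Then each of the following implies Projective Determinacy:
\begin{enumerate}[(I)]
\item $\WRP(\omega_2)$.
\item The tree property at $\omega_2$.
\item The Proper Forcing Axiom for posets of size continuum.
\end{enumerate}
\end{corollary}

\begin{proof}[Proof of Corollary \ref{pd_corollary}]
Each of these refutes $\square(\omega_2)$, by \cite{velickovic}, \cite{todorcevic_pairs} and \cite{todorcevic_pfa} respectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pd_theorem}]
We show by induction on $n$ that $H(\omega_2)$ is closed under $M_n^\#$. The statement for subsets of $\omega_2$ then follows from Corollary \ref{sharp_corollary}, and Projective Determinacy follows from the existence of $M_n^\#(x)$ for all $n$ and all reals $x$ \cite{neeman}. The case $n=0$ is Lemma \ref{base_case}. Assume the statement for $n$, and let $I$ be a saturated ideal.

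By recursion choose an increasing sequence $\langle X_\xi:\xi<\omega_2\rangle$ of transitive elementary substructures of $\langle H(\omega_2),\in,I\rangle$ of size $\aleph_1$, together with a set $B\subseteq\omega_2$, so that for each $\xi$:
\begin{enumerate}[(a)]
\item $B\cap[\omega_1\cdot\xi,\ \omega_1\cdot(\xi+1))$ codes $\langle X_\xi,\in,I\cap X_\xi\rangle$.
\item $B\cap\omega_1\cdot(\xi+1)\in X_{\xi+1}$.
\end{enumerate}
Let $H=\bigcup_{\xi<\omega_2}X_\xi$. Then $H\preceq H(\omega_2)$, and $a_\beta\in H$ for all limit $\beta<\omega_2$.

By Lemma \ref{zfc_models}, $Z_n(a_\beta)$ exists for each $\beta\in E$. By Theorem \ref{reflection_theorem}, $Z_n(a_{\omega_2})$ exists. Let $N$ be its initial segment witnessing $\psi_n$. Then $N$ is a transitive model of $\ZFC$ which is closed under $M_n^\#$ and contains $B$. So $H$ and $I\cap H$ belong to $N$.

\begin{claim}
$H(\omega_2)^N=H$.
\end{claim}

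\begin{proof}
The inclusion of $H$ in $H(\omega_2)^N$ follows from (a), and in particular $N$ computes $\omega_1$ and $\omega_2$ correctly. For the other inclusion it suffices to consider $x\in P(\omega_1)\cap N$. Take $Y\preceq Z_n(a_{\omega_2})$ of size $\aleph_1$ with $x\in Y$ and $Y\cap\omega_2=\beta\in\omega_2$. The collapse of $Y$ is a level over $a_\beta$ which satisfies $\psi_n$ and has no shorter level satisfying $\psi_n$ as an initial segment. So it is $Z_n(a_\beta)$, and it contains $x$. By Lemma \ref{absoluteness}(a), $Z_n(a_\beta)$ is definable in $H(\omega_2)$ from $a_\beta$. It therefore belongs to $H$, and so does $x$, since $H$ is transitive.
\end{proof}

By the claim, $I\cap H$ is a normal ideal on $\omega_1$ in $N$. It is saturated there, since an antichain of size $\aleph_2$ in $N$ would be one in $V$. The countable hulls which $N$ forms of its mice $M_k^\#(a)$, for $k\leq n$, lie in $H$. Since $H\preceq H(\omega_2)$, Lemma \ref{absoluteness}(a) and induction on $k$ show that $N$ recognizes these hulls as iterable. Hence $N$ satisfies that the universe is closed under $M_n^\#$.

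Lemma \ref{core_model} now applies inside $N$. It shows that $N$ satisfies that $H$ is closed under $M_{n+1}^\#$. By Lemma \ref{absoluteness}(a) this closure is a first order property of $H$. So it holds of $H(\omega_2)$, and the induction is complete.
\end{proof}

The application to $\Pmax$ uses only the case $n=0$ of Corollary \ref{sharp_corollary}.

\begin{theorem}\label{square_theorem}
Suppose that $V=L[B]$ for some $B\subseteq\omega_2$ and that every subset of $\omega_1$ has a sharp. Then $\square(\omega_2)$ holds.
\end{theorem}

\begin{corollary}\label{pmax_corollary}
Suppose that $L(\R)\models\AD$ and that $G\subseteq\Pmax$ is generic over $L(\R)$. Then $\square(\omega_2)$ holds in $L(\R)[G]$. Consequently $\WRP(\omega_2)$ fails in $L(\R)[G]$, and there is an $\omega_2$-Aronszajn tree in this model. The same is true of the $\Pmax$ extension of any model of $\AD^+$ of the form $L(A,\R)$ with $A\subseteq\R$.
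\end{corollary}

\begin{proof}[Proof of Corollary \ref{pmax_corollary}]
By \cite{woodin}, the extension has no new reals and satisfies $\ZFC$, $2^{\aleph_0}=\aleph_2$, and the saturation of the nonstationary ideal on $\omega_1$. Conditions in $\Pmax$ are coded by reals, so a single $B\subseteq\omega_2$ codes $\R$, $G$ and $A$. The extension is then $L[B]$. Every subset of $\omega_1$ has a sharp there by Lemma \ref{base_case}, and Theorem \ref{square_theorem} gives $\square(\omega_2)$. The two consequences follow from \cite{velickovic} and \cite{todorcevic_pairs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{square_theorem}]
If $\square(\omega_2)$ failed, then $B^\#$ would exist by Corollary \ref{sharp_corollary}. But $B^\#$ cannot belong to $L[B]$.
\end{proof}

\end{document}
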